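\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{conj}[theorem]{Conjecture}
{\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}}
\newtheorem*{thmgs}{Theorem GS}
\newtheorem*{thmis}{Theorem IS}
\numberwithin{equation}{section}

\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\K{{\mathbb K}}
\def\F{{\mathbb F}}
\def\E{{\mathbb E}}
\def\epsilon{\varepsilon}
\def\phi{\varphi}
\def\leq{\leqslant}
\def\geq{\geqslant}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\gr}{gr}

\title{The nilpotency class of random $p$-groups\\ and the Golod--Shafarevich threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
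\maketitle

\begin{abstract}
A finite $p$-group with $n$ generators needs more than $n^2/4$ relations. We prove that $\frac14$ is also the threshold for a typical presentation: for every prime $p$ and every $c>\frac14$, the pro-$p$ group with $n$ generators and $cn^2$ random relations is finite with probability tending to $1$. Its nilpotency class is $k$ when $\psi_{k+1}<c<\psi_k$, where $\psi_k=\frac14\cos^{-2}(\frac{\pi}{2k})$, and we find the logarithm of its order asymptotically. No presentation does better than a random one: the least number of relations of a $p$-group with $n$ generators and class less than $k$ is $(\psi_k+o(1))n^2$.
\end{abstract}

\section{Introduction}

In what follows $p$ is a fixed prime and $\K$ is an algebraically closed field of any characteristic. Presentations of $p$-groups are pro-$p$ presentations, and subgroups of pro-$p$ groups are closed. We write $\gamma_k(G)$ for the lower central series of $G$, so that $G$ has class less than $k$ when $\gamma_k(G)=1$. An associative or Lie algebra is {\it quadratic} if it is given by generators of degree $1$ and homogeneous relations of degree $2$. A subscript denotes a homogeneous component.

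We recall two forms of the Golod--Shafarevich theorem \cite{gosh,vin}; see also the survey \cite{ersh}.

\begin{thmgs}
{\rm(a)} Let $A$ be a quadratic associative algebra with $n$ generators and $r$ relations. If the coefficients of $1,z,\dots,z^k$ in $(1-nz+rz^2)^{-1}$ are positive, then $\dim A_k$ is at least the coefficient of $z^k$.

{\rm(b)} If a non-trivial finite $p$-group is given by a minimal set of $n$ generators and by $r$ relations, then $r>n^2/4$.
\end{thmgs}

The sharpness of these estimates has been studied since they appeared. Kostrikin \cite{kos} found finite $p$-groups with about $n^2/3$ relations, and Wisliceny \cite{wis} showed that the constant $\frac14$ cannot be improved. Anick \cite{ani} conjectured that (a) is attained by generic algebras, and that these vanish in the first degree where (a) allows it. Iyudu and Shkarin \cite{is} proved the following asymptotic form of the vanishing statement.

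\begin{thmis}
Let $k\geq2$ and $\phi_k=\frac14\cos^{-2}(\frac{\pi}{k+1})$. Over any field and for any $n$ there is a quadratic associative algebra $A$ with $n$ generators and at most $\phi_kn^2+n+\frac14$ relations such that $A_k=0$. Fewer than $\phi_kn^2$ relations never suffice.
\end{thmis}

Two questions remain in the original setting of $p$-groups. First, how many relations are needed for a given nilpotency class? Theorem~IS does not answer this. The natural graded object is a Lie algebra, and its enveloping algebra is never nilpotent. Second, is the threshold $\frac14$ reached only by specially designed presentations, such as those of \cite{wis}, or by almost all of them? Over an infinite field one example controls the generic case. Over the fixed field $\F_p$ this argument is unavailable, since a proper subvariety can contain nearly all the rational points. We answer both questions asymptotically, for every prime.

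\subsection{Results}

Put $\psi_1=\infty$ and
\begin{equation}\label{psi}
\psi_k=\frac14\cos^{-2}\Bigl(\frac{\pi}{2k}\Bigr)\quad\text{for }k\geq2.
\end{equation}
These numbers decrease to $\frac14$. The first of them are $\psi_2=\frac12$, $\psi_3=\frac13$, $\psi_4=1-\frac1{\sqrt2}$ and $\psi_5=\frac{5-\sqrt5}{10}$. Define polynomials $\ell_k(c)$ by
\begin{equation}\label{ell}
\sum_{k\geq1}\ell_k(c)z^k=-\log(1-z+cz^2).
\end{equation}
By Lemma~\ref{num} below, $\psi_k$ is the least positive root of $\ell_k$ for $k\geq2$.

\begin{definition}
Let $F$ be the free pro-$p$ group of rank $n$. Choose $r$ elements of the Frattini subgroup $\Phi(F)$ independently, according to its Haar measure. The quotient of $F$ by their normal closure is the {\it random group} $G_{n,r}$.
\end{definition}

This model was used by Boston and Ellenberg \cite{be}. The minimal number of generators of $G_{n,r}$ is $n$, and by Theorem~GS the group is infinite whenever $r\leq n^2/4$. Our main result describes the other side of the threshold.

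\begin{theorem}\label{random}
Let $r=r(n)$ satisfy $r/n^2\to c>\frac14$. Then $G_{n,r}$ is finite with probability tending to $1$. If $\psi_{k+1}<c<\psi_k$, then with probability tending to $1$ its nilpotency class is exactly $k$, and
$$
n^{-k}\log_p|G_{n,r}|\longrightarrow\ell_k(c)\quad\text{in probability.}
$$
\end{theorem}

The same constants govern arbitrary presentations.

\begin{theorem}\label{extremal}
Let $k\geq2$. Let $r_{n,k}$ be the least number of relations of a finite $p$-group of class less than $k$ whose minimal number of generators is $n$. Then $\lim\limits_{n\to\infty}r_{n,k}/n^2=\psi_k$. The limit is the same if infinite pro-$p$ groups of class less than $k$ are allowed.
\end{theorem}

The case $k=2$ is elementary, and $\psi_3$ is the constant in Kostrikin's examples. We know of no earlier determination of the limit for any $k\geq4$. Since $\psi_k=\phi_{2k-1}$, a given density of relations kills a group in about half the degree in which it kills an associative algebra.

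The proofs rest on two results. The first concerns Lie algebras. Let $D_k(n,r)$ be the least value of $\dim L_k$ over all quadratic Lie $\K$-algebras $L$ with $n$ generators and $r$ relations. Relations are allowed to be zero, so $D_k(n,r)$ does not increase with $r$.

\begin{theorem}\label{lie}
Let $k\geq2$ and let $r=r(n)$ satisfy $r/n^2\to c>0$.
\begin{itemize}
\item[\rm(a)] If $c\leq\psi_k$, then $D_k(n,r)=(\ell_k(c)+o(1))n^k$.
\item[\rm(b)] If $c>\psi_k$, then $D_k(n,r)=0$ for all large $n$.
\end{itemize}
\end{theorem}

This is an asymptotic Lie analogue of Anick's conjecture. For Lie superalgebras the corresponding expected dimensions were considered by Fr\"oberg and L\"ofwall \cite{fl}.

The second result passes from generic relations to random ones. It says that random relations over any finite field do almost as well as the best relations over any extension, once a few more of them are taken.

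\begin{theorem}\label{transfer}
Let $P$, $X$, $Y$ be finite dimensional spaces over $\F_q$ with a bilinear map $P\times X\to Y$, $(f,x)\mapsto fx$. Let $\K\supset\F_q$, let $g_1,\dots,g_m\in P\otimes\K$, and let $D$ be the codimension of $\sum_jg_j(X\otimes\K)$ in $Y\otimes\K$. If $1\leq t\leq m$ and $f_1,\dots,f_{m+t}$ are independent uniformly distributed elements of $P$, then
$$
\E\,\codim\sum_{i=1}^{m+t}f_iX\ \leq\ D+e^{-t^2/(12m)}\dim Y.
$$
\end{theorem}

For instance, it shows that the behaviour found in Theorem~IS is typical, even over $\F_2$.

\begin{corollary}\label{assoc}
Let $A$ be the associative $\F_q$-algebra with $n$ generators and $r$ independent uniformly distributed quadratic relations, and let $n\to\infty$. If $k\geq2$ is fixed and $r\geq\phi_kn^2+5n\sqrt{k\log n}$, then $A_k=0$ with probability tending to $1$. If $r\geq\frac{n^2}4+n^{5/4}$, then $A$ is finite dimensional with probability tending to $1$.
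\end{corollary}

Here is a numerical instance of the first two theorems.

\begin{example}
A random pro-$p$ group with $n$ generators and $\lfloor0.3n^2\rfloor$ relations typically has class $3$ and order $p^{(1/30+o(1))n^3}$. With $\lfloor0.28n^2\rfloor$ relations it typically has class $4$ and order $p^{(0.0092+o(1))n^4}$. For large $n$, no choice of $\lfloor0.28n^2\rfloor$ relations in $\Phi(F)$ gives a group of class $3$.
\end{example}

\section{Preliminary lemmas}

Vector spaces in this section are finite dimensional over $\K$. A property holds for a {\it generic} point of an affine space if it holds on a non-empty Zariski open set. Finitely many such properties can be imposed at once.

Define polynomials $a_s=a_s(c)$ by $\sum_{s\geq0}a_sz^s=(1-z+cz^2)^{-1}$.

\begin{lemma}\label{num}
Let $k\geq2$ and $0<c\leq\psi_k$. Then $a_0,\dots,a_k$ and $\ell_1(c),\dots,\ell_{k-1}(c)$ are positive, while $\ell_k(c)\geq0$ with equality exactly for $c=\psi_k$. The numbers $\sigma_s=a_s/a_{s-1}$ satisfy $\sigma_1=1$ and
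\begin{equation}\label{sigma}
\sigma_{s+1}=1-\frac c{\sigma_s},\qquad \sigma_s\geq2c,\qquad
(s+1)\ell_{s+1}(c)=a_s\Bigl(1-\frac{2c}{\sigma_s}\Bigr)\qquad(1\leq s\leq k-1).
\end{equation}
\end{lemma}

\begin{proof}
Write $1-z+cz^2=(1-\alpha z)(1-\beta z)$. Then $s\ell_s=\alpha^s+\beta^s$ and $a_s=\sum_{i=0}^s\alpha^i\beta^{s-i}$. If $c\leq\frac14$, then $\alpha,\beta>0$ and all these numbers are positive. Otherwise $\alpha,\beta=\sqrt c\,e^{\pm i\tau}$ with $\cos\tau=\frac1{2\sqrt c}$. Here $0<\tau\leq\frac\pi{2k}$, with equality exactly for $c=\psi_k$. The signs are read off from $s\ell_s=2c^{s/2}\cos s\tau$ and $a_s=c^{s/2}\sin((s+1)\tau)/\sin\tau$.

The first formula in (\ref{sigma}) is the recurrence $a_{s+1}=a_s-ca_{s-1}$. Differentiating (\ref{ell}) gives $(s+1)\ell_{s+1}=a_s-2ca_{s-1}$, which yields the other two.
\end{proof}

The next observation goes back to Flanders \cite{fla}.

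\begin{lemma}\label{flan}
Let $\mathcal B$ be a linear space of maps between two vector spaces, and let $B\in\mathcal B$ have maximal rank. Then $\sum_{B'\in\mathcal B}B'(\ker B)$ lies in the image of $B$. In particular, its dimension is at most $\rk B$.
\end{lemma}

\begin{proof}
Let $Bx_1,\dots,Bx_\rho$ be a basis of the image. Suppose that $Bx=0$ and that $B'x$ is outside the image. The vectors $(B+yB')x_1,\dots,(B+yB')x_\rho,B'x$ are independent for $y=0$, hence for some non-zero $y\in\K$. For this $y$ they all lie in the image of $B+yB'$, which contradicts maximality.
\end{proof}

The following lemma, in the spirit of Green's restriction theorem \cite{gre}, will turn a small homogeneous component into a zero one.

\begin{lemma}\label{restr}
Let $t\in\N$ and let $\Lambda$ be a space of $k$-linear forms on $V$ with $\dim\Lambda<t^k$. There is a subspace $W\subseteq V$ with $\dim W\leq kt$ such that no non-zero form in $\Lambda$ vanishes whenever one of its arguments lies in $W$.
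\end{lemma}

\begin{proof}
We use induction on $k$. For $k=0$ we have $\Lambda=0$. Let $k\geq1$ and put $\Lambda_0=\Lambda$. For $1\leq i\leq t$ choose $v_i\in V$ so that the map $\lambda\mapsto\lambda(\cdot,\dots,\cdot,v_i)$ on $\Lambda_{i-1}$ has maximal rank, and let $\Lambda_i$ be its kernel. For some $i$ this rank is less than $t^{k-1}$. By Lemma~\ref{flan}, the forms $\lambda(\cdot,\dots,\cdot,v)$ with $\lambda\in\Lambda_i$ and $v\in V$ span a space $\Lambda'$ of dimension less than $t^{k-1}$.

Let $W'$ be the subspace given by the induction hypothesis for $\Lambda'$, and let $W$ be spanned by $W'$ and $v_1,\dots,v_i$. Suppose that $\lambda\in\Lambda$ vanishes whenever an argument is in $W$. Then $\lambda\in\Lambda_i$, and every $\lambda(\cdot,\dots,\cdot,v)$ is zero by the choice of $W'$. Hence $\lambda=0$.
\end{proof}

\begin{definition}\label{system}
A {\it system} consists of a space $Y$ and finitely many linear maps $\mu_i:X_i\otimes V_i\to Y$. For a subspace $\Lambda\subseteq Y^*$, let $\partial_i\Lambda\subseteq X_i^*$ be the span of the functionals $x\mapsto\lambda(\mu_i(x\otimes v))$ with $\lambda\in\Lambda$ and $v\in V_i$. The system is {\it $h$-bounded} if
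$$
\dim\Lambda\leq h\sum_i\dim\partial_i\Lambda\quad\text{for every subspace }\Lambda\subseteq Y^*.
$$
A {\it family of size $(m,e)$} consists of a space $E$ of dimension $e$ and elements $\nu_{i,a}\in V_i\otimes E$, for all $i$ and $1\leq a\leq m$. Such a family $\nu$ defines a map
$$
\Psi_\nu:Y^*\otimes E^*\to\bigoplus_i(X_i^*)^m,
$$
whose $(i,a)$-component sends $\lambda$ to the functional $x\mapsto\lambda\bigl((\mu_i\otimes1_E)(x\otimes\nu_{i,a})\bigr)$.
\end{definition}

Boundedness is a semistability condition in the sense of King \cite{king}. By the work of Crawley-Boevey \cite{cb}, conditions of this kind control the generic rank of $\Psi_\nu$ as $e\to\infty$. We need a version in which $e$ is much smaller than $\dim Y$.

\begin{lemma}\label{inj}
For every $\delta>0$ there is $\kappa>1$ with the following property. If a system is $h$-bounded with $h\geq1$, and if $m\geq(1+\delta)he$ and $e\dim Y<\kappa^e$, then $\Psi_\nu$ is injective for some family $\nu$ of size $(m,e)$.
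\end{lemma}

\begin{proof}
Let $u(m,e)$ be the least value of $\dim\ker\Psi_\nu$ over families of size $(m,e)$. Then $u(0,e)=e\dim Y$ and $u(m,0)=0$. We claim that for $m,e\geq1$,
\begin{equation}\label{walk1}
(1+h)\,u(m,e)\leq u(m,e-1)+h\,u(m-1,e).
\end{equation}
Fix $E$ and a non-zero $w_0\in E$, and take $\nu$ generic. Then $Z=\ker\Psi_\nu$ has dimension $u(m,e)$. Deleting the elements $\nu_{i,m}$ gives a family whose kernel $Z'\supseteq Z$ has dimension $u(m-1,e)$. Projecting $E$ onto $E/\K w_0$ gives a family whose kernel has dimension $u(m,e-1)$.

Let $\Lambda\subseteq Y^*$ be the span of all $\lambda(\cdot\otimes w)$ with $\lambda\in Z$ and $w\in E$. The kernel of the map $Z\to\Lambda$, $\lambda\mapsto\lambda(\cdot\otimes w_0)$, is the kernel for the projected family. Hence
$$
u(m,e)-u(m,e-1)\leq\dim\Lambda.
$$
The components $(i,m)$ of $\Psi_\nu$ form a map $B:Z'\to\bigoplus_iX_i^*$ with kernel $Z$. As the elements $\nu_{i,m}$ vary, these maps form a linear space $\mathcal B$. The rank of $B$ is maximal in $\mathcal B$ because $\dim Z$ is minimal. Taking one $\nu_{i,m}$ of the form $v\otimes w$ and the others zero, we see that $\sum_{B'\in\mathcal B}B'Z=\bigoplus_i\partial_i\Lambda$. By Lemma~\ref{flan},
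$$
\sum_i\dim\partial_i\Lambda\leq u(m-1,e)-u(m,e).
$$
The last two displays and $h$-boundedness give (\ref{walk1}).

Let $0<x<1$. Since $(1-x)+h(1+x/h)=1+h$, induction on $m+e$ using (\ref{walk1}) gives
$$
u(m,e)\leq e\dim Y\cdot(1-x)^{-e}(1+x/h)^{-m}.
$$
As $h\geq1$, we have $(1+x/h)^h\geq1+x$. Thus for $m\geq(1+\delta)he$ we get $u(m,e)\leq\kappa^{-e}e\dim Y$, where $\kappa=(1-x)(1+x)^{1+\delta}$. If $x$ is small in terms of $\delta$, then $\kappa>1$. The hypothesis now gives $u(m,e)<1$.
\end{proof}

A family that is too short to be injective can still have its proportional share of the rank, on all subspaces simultaneously.

\begin{lemma}\label{share}
Let $k\in\N$, $0<\rho\leq\sigma$ and $0<\theta<\rho/\sigma$. For all large $b\in\N$, every $\sigma b$-bounded system with $\dim Y\leq b^k$ has a family $\nu$ of size $(\lfloor\rho b^2\rfloor,b)$ such that
\begin{equation}\label{shr}
\rk\bigl(\Psi_\nu|_{\Lambda\otimes E^*}\bigr)\geq\theta b\dim\Lambda\quad\text{for every subspace }\Lambda\subseteq Y^*.
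\end{equation}
\end{lemma}

\begin{proof}
Choose positive integers $g<t$ and $\delta>0$ with $\theta<g/t$ and $(1+\delta)g/t<\rho/\sigma$. Put $e=\lfloor\sqrt b\rfloor$ and $m_0=\lceil(1+\delta)\sigma be/t\rceil$. For large $b$, Lemma~\ref{inj} gives a family of size $(tm_0,e)$, on a space $E_0$, whose map is injective. Divide the indices $a$ into $t$ groups of size $m_0$, and write this map accordingly as $(\Psi^1,\dots,\Psi^t)$. For $J\subseteq\{1,\dots,t\}$ let $\nu^J$ be the subfamily formed by the groups in $J$.

For a subspace $U\subseteq Y^*\otimes E_0^*$ put $U_j=U\cap\ker\Psi^1\cap\dots\cap\ker\Psi^j$, so that $U_0=U$ and $U_t=0$. If $j\in J$, then $\ker\Psi_{\nu^J}$ has the same intersection with $U_{j-1}$ as with $U_j$. Hence
$$
\rk(\Psi_{\nu^J}|_U)\geq\sum_{j\in J}\dim(U_{j-1}/U_j).
$$
Let $J$ run over the $t$ intervals of length $g$ modulo $t$. Each $j$ belongs to $g$ of them, so
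\begin{equation}\label{cyc}
\sum_J\rk(\Psi_{\nu^J}|_U)\geq g\dim U.
\end{equation}

Now take the direct sum of $w=\lfloor b/(te)\rfloor$ copies of each of these $t$ families, every copy having its own copy of $E_0$. The result has size $(wtgm_0,wte)$. Here $wte\leq b$, and
$$
wtgm_0\leq(1+\delta)\sigma\frac gt\,b^2+\frac{gb}e\leq\lfloor\rho b^2\rfloor
$$
for large $b$. Enlarge the space to dimension $b$ and add zero elements to obtain a family $\nu$ of the required size. Applying (\ref{cyc}) to $U=\Lambda\otimes E_0^*$ shows that the rank in (\ref{shr}) is at least $wge\dim\Lambda$. It remains to note that $wge/b\to g/t>\theta$.
\end{proof}

\section{Proofs of Theorem~\ref{transfer} and Corollary~\ref{assoc}}

We shall exchange the elements $g_j$ for random elements one at a time. The cost of an exchange is bounded by a second difference of the expected codimension, and this leads to a discrete diffusion inequality. A subscript $\K$ denotes extension of scalars, and $f,f',f''$ are uniformly distributed elements of $P$.

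We need the multiplicity form of the Schwartz--Zippel lemma \cite{dkss}. It states that if $Q\in\K[y_1,\dots,y_N]$ is non-zero and $S\subset\K$ is finite, then the average order of vanishing of $Q$ at the points of $S^N$ is at most $\deg Q/|S|$. The following consequence is known; compare \cite[Section~5]{mz}.

\begin{lemma}\label{avg}
Let $M$ be a $\K$-linear map from $P_\K$ to a space of matrices over $\K$. Then $\rk M(g)\leq2\,\E\rk M(f)$ for every $g\in P_\K$.
\end{lemma}

\begin{proof}
Let $\rho=\rk M(g)$. Some $\rho\times\rho$ minor of $M$ is a non-zero polynomial of degree $\rho$ on $P_\K$. It vanishes at $f$ to order at least $\rho-\rk M(f)$. Hence $\rho-\E\rk M(f)\leq\rho/q\leq\rho/2$.
\end{proof}

For a subspace $I\subseteq Y_\K$ and $g\in P_\K$, let $\rk_Ig$ be the rank of the map $\bar g:X_\K\to Y_\K/I$ induced by $g$.

\begin{lemma}\label{swap}
Let $\Delta_0=\E\rk_If$ and $\Delta_1=\E\rk_{I+f'X_\K}f$, where $f$ and $f'$ are independent. Then $\rk_Ig\leq\Delta_0+2(\Delta_0-\Delta_1)$ for every $g\in P_\K$.
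\end{lemma}

\begin{proof}
Put $f''=f+f'$, which is also independent of $f$, and write $N(f)=\ker\bar f$. The element $f$ maps both $N(f)$ and $N(f'')$ into $I+f'X_\K$. Thus $\E\dim(N(f)+N(f''))\leq\dim X-\Delta_1$. Since $\E\dim N(f'')=\dim X-\Delta_0$, we get
$$
\E\rk\bigl(\bar f''|_{N(f)}\bigr)=\E\bigl[\dim(N(f)+N(f''))-\dim N(f'')\bigr]\leq\Delta_0-\Delta_1.
$$
For fixed $f$, Lemma~\ref{avg} gives
$$
\rk_Ig\leq\codim N(f)+\rk\bigl(\bar g|_{N(f)}\bigr)\leq\rk_If+2\,\E_{f''}\rk\bigl(\bar f''|_{N(f)}\bigr).
$$
Averaging over $f$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{transfer}}]
Let $f_1,f_2,\dots$ be independent. For $i\geq0$ and $0\leq j\leq m$ let $I_{i,j}\subseteq Y_\K$ be the sum of the images of $f_1,\dots,f_i,g_1,\dots,g_j$, and put $u(i,j)=\E\codim I_{i,j}$. For $i\geq1$ and $j<m$, apply Lemma~\ref{swap} to $I=I_{i-1,j}$ and $g=g_{j+1}$ and take expectations. We obtain
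$$
u(i-1,j)-u(i-1,j+1)\leq u(i-1,j)-u(i,j)+2\bigl(u(i-1,j)-2u(i,j)+u(i+1,j)\bigr),
$$
that is,
\begin{equation}\label{walk2}
5u(i,j)\leq u(i-1,j+1)+2u(i-1,j)+2u(i+1,j).
\end{equation}

Put $x=t/(6m)\leq\frac16$ and
$$
w(i,j)=D+\exp\bigl(x(m-i-j)+3x^2(m-j)\bigr)\dim Y.
$$
For such $x$ we have $e^{-3x^2}+4\cosh x\leq(1-2.8x^2)+(4+2.1x^2)\leq5$. Therefore $w$ satisfies (\ref{walk2}) with the inequality reversed.

We show that $u\leq w$ by descending induction on $j$. For $j=m$ we have $u(i,m)\leq D\leq w(i,m)$. Assume the claim for $j+1$ and put $y_i=u(i,j)-w(i,j)$. Then $y_0\leq0$, since $w(0,j)\geq\dim Y$, and $5y_i\leq2y_{i-1}+2y_{i+1}$ for $i\geq1$. The number $M=\sup_iy_i$ is finite. If it were positive, we would get $M\leq\frac45M$. So $M\leq0$, as required.

Finally, $u(m+t,0)\leq w(m+t,0)=D+e^{-t^2/(12m)}\dim Y$.
\end{proof}

\begin{proof}[Proof of Corollary~{\rm\ref{assoc}}]
Let $n$ be large and $2\leq k\leq n$. Put $V=\F_q^n$, $P=V^{\otimes2}$, $Y=V^{\otimes k}$ and $X=(V^{\otimes(k-2)})^{k-1}$. An element of $P$ acts on the $k-1$ summands of $X$ by insertion in the $k-1$ possible places. Then $A_k=Y/\sum_if_iX$, where the $f_i$ are the relations.

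By Theorem~IS we can apply Theorem~\ref{transfer} with $D=0$ and some $m$ satisfying $n^2/4\leq m\leq\min\{n^2,\phi_kn^2+n+\frac14\}$. Take $t=\lceil4n\sqrt{k\log n}\rceil\leq m$. If $r\geq\phi_kn^2+5n\sqrt{k\log n}$, then $r\geq m+t$, and so $\E\dim A_k\leq n^kn^{-4k/3}\to0$. This proves the first statement. For the second, take $k=\lfloor n^{2/5}\rfloor$ and use $\phi_k=\frac14+O(k^{-2})$.
\end{proof}

\section{Proof of Theorem~\ref{lie}}

Assume first that $0<c\leq\psi_k$. We divide the generators into colours and study the monomials in which no colour is repeated.

Fix $N\geq k$. Let $V_1,\dots,V_N$ be spaces of dimension $b$, and put $m=\lfloor2cb^2\rfloor$. For $i<j$ choose elements $\nu_{ij,a}\in V_i\otimes V_j$ with $1\leq a\leq m$. These choices form an affine space $\Omega$. If $\nu_{ij,a}=\sum v\otimes w$, put $\nu_{ji,a}=-\sum w\otimes v$. Let $L$ be the Lie algebra generated by $V_1\oplus\dots\oplus V_N$ subject to the relations
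\begin{equation}\label{rel}
\nu_{ij,a}+\nu_{ji,a}=\sum[v,w]=0.
\end{equation}
Its enveloping algebra $A$ is the quotient of the tensor algebra $\mathcal F$ by the same relations. For $T\subseteq\{1,\dots,N\}$ let $\mathcal F(T)$, $A(T)$ and $L(T)$ be the components of degree one in each $V_i$ with $i\in T$ and of degree zero in the other $V_i$. We regard $A(T)^*$ as a subspace of $\mathcal F(T)^*$.

The multiplication maps $A(T\setminus i)\otimes V_i\to A(T)$ with $i\in T$ form a system, which we call $\Sigma(T)$. It depends only on the relations between colours in $T$. For $j\notin T$, the elements $\nu_{ij,a}$ with $i\in T$ form a family of size $(m,b)$ for $\Sigma(T)$, with $E=V_j$. Let $\Psi_{T,j}$ be the corresponding map on $A(T)^*\otimes V_j^*$.

\begin{lemma}\label{main}
Let $1\leq s\leq k-1$. The following statements hold.
\begin{itemize}
\item[$({\rm B}_s)$] Let $\sigma>\sigma_s$. For all large $b$ and a generic point of $\Omega$, every system $\Sigma(T)$ with $|T|=s$ is $\sigma b$-bounded.
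\item[$({\rm R}_s)$] Let $0<\theta<2c/\sigma_s$. For all large $b$ and a generic point of $\Omega$,
\begin{equation}\label{rank}
\rk\bigl(\Psi_{T,j}|_{\Lambda\otimes V_j^*}\bigr)\geq\theta b\dim\Lambda
\end{equation}
whenever $|T|=s$, $j\notin T$ and $\Lambda\subseteq A(T)^*$.
\end{itemize}
\end{lemma}

\begin{proof}
If $T=\{i\}$, then $A(T)=V_i$ and $\dim\partial_i\Lambda=1$ for every $\Lambda\neq0$. This gives $({\rm B}_1)$. It remains to prove two implications.

\smallskip
{\it $({\rm B}_s)$ implies $({\rm R}_s)$.} We may fix $T$ and $j$. Pick $\sigma>\sigma_s$ with $\theta<2c/\sigma$, and note that $2c\leq\sigma$ by (\ref{sigma}). For large $b$ we can choose the relations inside $T$ so that $\Sigma(T)$ is $\sigma b$-bounded. Moreover $\dim A(T)\leq s!\,b^s\leq b^k$. The elements $\nu_{ij,a}$ with $i\in T$ are still free, so Lemma~\ref{share} provides a point of $\Omega$ at which (\ref{rank}) holds for all $\Lambda$.

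The set of such points is open. Indeed, $\Psi_{T,j}$ is the restriction of a map
$$
\mathcal F(T)^*\otimes V_j^*\to\bigoplus_{i\in T}(\mathcal F(T\setminus i)^*)^m
$$
which depends linearly on the point of $\Omega$. On the product of $\Omega$ with a Grassmannian of $\mathcal F(T)^*$, both the inclusion $\Lambda\subseteq A(T)^*$ and the failure of (\ref{rank}) are closed conditions. Since Grassmannians are projective, the set they define has closed image in $\Omega$.

\smallskip
{\it $({\rm R}_s)$ implies $({\rm B}_{s+1})$.} Let $|S|=s+1$ and $\Lambda\subseteq A(S)^*$. Sorting words by their last letter gives $\mathcal F(S)=\bigoplus_{j\in S}\mathcal F(S\setminus j)\otimes V_j$. Accordingly, each $\lambda\in\Lambda$ has components
$$
\lambda_j\in U_j:=\partial_j\Lambda\otimes V_j^*\subseteq A(S\setminus j)^*\otimes V_j^*.
$$
Since $\lambda$ vanishes on the ideal generated by (\ref{rel}),
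\begin{equation}\label{pair}
\lambda_j(x\,\nu_{ij,a})+\lambda_i(x\,\nu_{ji,a})=0
\end{equation}
for all distinct $i,j\in S$, all $a$ and all $x\in\mathcal F(S\setminus\{i,j\})$.

Write the restriction of $\Psi_{S\setminus j,\,j}$ to $U_j$ as $(\Psi_j^-,\Psi_j^+)$, where $\Psi_j^-$ collects the components with $i<j$ and $\Psi_j^+$ those with $i>j$. If $\lambda_i=0$ for all $i<j$, then (\ref{pair}) says that $\Psi_j^-\lambda_j=0$. Filtering $\Lambda$ by the first non-zero component therefore gives
$$
\dim\Lambda\leq\sum_{j\in S}(\dim U_j-\rk\Psi_j^-).
$$
Filtering by the last non-zero component gives the same inequality with $\Psi_j^+$. By (\ref{rank}), $\rk\Psi_j^-+\rk\Psi_j^+\geq\theta\dim U_j$. Averaging the two inequalities, we obtain
$$
\dim\Lambda\leq\Bigl(1-\frac\theta2\Bigr)\,b\sum_{j\in S}\dim\partial_j\Lambda.
$$
As $\theta$ tends to $2c/\sigma_s$, the factor $1-\theta/2$ tends to $1-c/\sigma_s=\sigma_{s+1}$. This proves $({\rm B}_{s+1})$.
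\end{proof}

\begin{corollary}\label{multi}
Let $\epsilon>0$. For all large $b$ and a generic point of $\Omega$, we have $\dim L(S)\leq k!\,(\ell_k(c)+\epsilon)b^k$ whenever $|S|=k$.
\end{corollary}

\begin{proof}
Taking $\Lambda=A(T)^*$ in $({\rm B}_s)$ gives $\dim A(T)\leq\sigma b\sum_{i\in T}\dim A(T\setminus i)$. Since $\sigma_1\cdots\sigma_{k-1}=a_{k-1}$, it follows that for any fixed $\epsilon'>0$ and large $b$,
$$
\dim A(T)\leq(k-1)!\,(a_{k-1}+\epsilon')b^{k-1}\quad\text{when }|T|=k-1.
$$
Write $S=T\cup\{j\}$. By the Jacobi identity, $L(S)$ is spanned by the monomials $[v_1,[v_2,\dots,[v_{k-1},w]\dots]]$ with $w\in V_j$. Thus the adjoint action maps $A(T)\otimes V_j$ onto $L(S)$. By (\ref{rel}) it kills the elements $x\,\nu_{ij,a}$ with $x\in A(T\setminus i)$. So $L(S)^*$ embeds in $\ker\Psi_{T,j}$, and $({\rm R}_{k-1})$ gives
$$
\dim L(S)\leq(1-\theta)\,b\dim A(T).
$$
By (\ref{sigma}), $(1-2c/\sigma_{k-1})a_{k-1}=k\ell_k(c)$. The claim follows on taking $\epsilon'$ small and $\theta$ close to $2c/\sigma_{k-1}$.
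\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{lie}(a)}]
Put $b=\lfloor n/N\rfloor$, take $L$ as in Corollary~\ref{multi}, and adjoin $n-Nb<N$ further generators freely. The number of relations is $\binom N2m\leq c(1-\frac1N)n^2$, which is at most $r$ for large $n$.

The component of degree $k$ is spanned by the left-normed brackets of $k$ generators. At most $\binom k2n^k/N$ of these repeat a colour, and at most $kNn^{k-1}$ involve an adjoined generator. The others lie in the $\binom Nk$ spaces $L(S)$. Hence
$$
\limsup_{n\to\infty}\frac{D_k(n,r)}{n^k}\leq\ell_k(c)+\epsilon+\frac1N\binom k2.
$$
Since $\epsilon$ and $N$ are arbitrary, this is the required upper bound.

For the lower bound, let $L$ now be a Lie algebra with $n$ generators and $r$ generic quadratic relations, and let $A$ be its enveloping algebra. Then $\dim L_j=D_j(n,r)$ for all $j\leq k$. Since $c\leq\psi_j$ for these $j$, the upper bound gives $\dim L_j\leq(\ell_j(c)+o(1))n^j$. By the Poincar\'e--Birkhoff--Witt theorem,
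\begin{align*}
\dim A_k-\dim L_k&=\sum\ \prod_{j<k}\binom{\dim L_j+m_j-1}{m_j}\\
&\leq\Bigl(\sum\ \prod_{j<k}\frac{\ell_j(c)^{m_j}}{m_j!}+o(1)\Bigr)n^k=(a_k-\ell_k(c)+o(1))n^k.
\end{align*}
Here the sums run over non-negative integers $m_j$ with $\sum_{j<k}jm_j=k$, and the last equality comes from exponentiating (\ref{ell}). On the other hand, Theorem~GS(a) and Lemma~\ref{num} give $\dim A_k\geq(a_k-o(1))n^k$. Therefore $\dim L_k\geq(\ell_k(c)-o(1))n^k$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{lie}(b)}]
Let $c>\psi_k$ and choose $\delta>0$ with $\psi_k(1+k\delta)^2<c$. Put $t=\lceil\delta n\rceil$, $n'=n+kt$ and $r'=\lfloor\psi_kn'^2\rfloor$. Since $\ell_k(\psi_k)=0$, part (a) gives a quadratic Lie algebra $L$ with $n'$ generators and $r'$ relations such that $\dim L_k=o(n^k)$. For large $n$ we have $r'\leq r$ and $\dim L_k<t^k$.

The left-normed bracket identifies $L_k^*$ with a space of $k$-linear forms on $L_1$. Take $W\subseteq L_1$ as in Lemma~\ref{restr}, and enlarge it to dimension $kt$. The quotient $\bar L$ of $L$ by the ideal generated by $W$ has $n$ generators and $r'$ quadratic relations. A functional on $\bar L_k$ gives a form in $L_k^*$ that vanishes whenever an argument lies in $W$. Hence $\bar L_k=0$ and $D_k(n,r)=0$.
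\end{proof}

\section{Proofs of Theorems~\ref{random} and~\ref{extremal}}

In this section $\K=\overline{\F}_p$. Let $F$ be the free pro-$p$ group on $x_1,\dots,x_n$ and let $\mathcal L$ be the free Lie $\F_p$-algebra of rank $n$. For a pro-$p$ group $G$, commutators make $\gr G=\bigoplus_j\gamma_j(G)/\gamma_{j+1}(G)$ a Lie $\Z_p$-algebra generated in degree $1$. By the Magnus--Witt theorem, $\gr F$ is free, so that $\gr F/p\gr F=\mathcal L$. Long commutators are left-normed.

The algebra $\gr G$ may have relations that do not follow from the quadratic parts of the relations of $G$. The next lemma shows that they have no effect on the leading asymptotics.

\begin{lemma}\label{lower}
Let $k\geq2$ and let $G$ be the quotient of $F$ by $r$ relations lying in $\Phi(F)$. Then $\gamma_k(G)/\gamma_{k+1}(G)$ has an elementary abelian quotient of dimension at least
$$
D_k(n,r)-k(n^{k-1}+rn^{k-3}).
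$$
\end{lemma}

\begin{proof}
The images of the relators in $F/\gamma_2(F)=\Z_p^n$ generate a submodule. By Nakayama's lemma, at most $n$ of them already generate it; call these relators {\it special}. Multiplying the other relators by $p$-adic powers of the special ones, we may assume that they lie in $\gamma_2(F)$. Their images in $\mathcal L_2$ generate an ideal $I$ of $\mathcal L$, and $\dim\mathcal L_k/I_k\geq D_k(n,r)$.

Let $M$ be the kernel of $\gamma_k(F)\to\mathcal L_k/I_k$. It contains $\gamma_{k+1}(F)$, so it is normal in $F$. Put $\Gamma=F/M$. Then $\gamma_{k+1}(\Gamma)=1$ and $\gamma_k(\Gamma)\cong\mathcal L_k/I_k$.

Let $R_0$ be the normal closure of the relators in $\Gamma$, and put $R_{j+1}=[R_j,\Gamma]$. This series reaches $1$. The abelian group $R_j/R_{j+1}$ is generated by the commutators $[w,x_{i_1},\dots,x_{i_j}]$, where $w$ is a relator. If $w$ is not special, such a commutator is trivial in $\Gamma$ for $j\geq k-2$, by the definition of $I$. If $w$ is special, it is trivial for $j\geq k-1$, because the image of $w$ in $F/\gamma_2(F)$ is divisible by $p$. So the factors $R_j/R_{j+1}$ need at most $k(n^{k-1}+rn^{k-3})$ generators altogether.

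A subgroup of an abelian pro-$p$ group needs no more generators than the group itself. Hence the same number bounds the dimension of $R_0\cap\gamma_k(\Gamma)$. Finally, $\gamma_k(\Gamma)/(R_0\cap\gamma_k(\Gamma))=\gamma_k(\Gamma/R_0)$ is a quotient of $\gamma_k(G)/\gamma_{k+1}(G)$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{random}}]
Write $G=G_{n,r}$, and let $H$ be the quotient of $F$ by the first $2n$ relators. The images of these relators in $p\Z_p^n/p^2\Z_p^n\cong\F_p^n$ are independent and uniformly distributed. There are fewer than $p^n$ hyperplanes in $\F_p^n$, so the images span it with probability at least $1-p^{-n}$. We condition on any values of the first $2n$ relators for which they do. The estimates below are uniform in these values.

Now $H/\gamma_2(H)=\F_p^n$. Thus $\gr H$ is annihilated by $p$ and is a quotient of $\mathcal L$. Moreover $\Phi(F)$ maps onto $\Phi(H)=\gamma_2(H)$. The images of the remaining $r-2n$ relators in $\gamma_2(H)/\gamma_3(H)$ are therefore independent and uniformly distributed. Choose for each image, independently and uniformly, a preimage in $\mathcal L_2$. We obtain independent uniformly distributed elements $f_1,\dots,f_{r-2n}$ of $\mathcal L_2$, and $\gr G$ is a quotient of
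$$
L=\mathcal L/(f_1,\dots,f_{r-2n}).
$$

For fixed $j\geq2$ apply Theorem~\ref{transfer} to $P=\mathcal L_2$, $X=\mathcal L_1^{\otimes(j-2)}$ and $Y=\mathcal L_j$, with $f(v_1\otimes\dots\otimes v_{j-2})=[f,v_1,\dots,v_{j-2}]$. Then $L_j=Y/\sum_if_iX$. Take $t=\lfloor n^{3/2}\rfloor$ and $m=r-2n-t$, so that $m/n^2\to c$. Let $g_1,\dots,g_m$ be relations over $\K$ attaining $D_j(n,m)$. We get
\begin{equation}\label{exp}
\E\dim L_j\leq D_j(n,m)+n^je^{-t^2/(12m)}=D_j(n,m)+o(1).
\end{equation}

Since $c>\frac14$, there is $k$ with $\psi_{k+1}<c$. For any such $k$, Theorem~\ref{lie}(b) and (\ref{exp}) show that $L_{k+1}=0$ with probability tending to $1$. In that case $\gamma_{k+1}(G)=\gamma_{k+2}(G)$. The lower central series of a pro-$p$ group has trivial intersection, so $\gamma_{k+1}(G)=1$. Thus $G$ is finite, of class at most $k$.

Suppose in addition that $c<\psi_k$. If $k=1$, then $G=\F_p^n$ with probability tending to $1$, and we are done. Let $k\geq2$ and put $\xi=n^{-k}\dim\gamma_k(G)/\gamma_{k+1}(G)$. By (\ref{exp}) and Theorem~\ref{lie}(a), $\E\,\xi\leq\ell_k(c)+o(1)$. By Lemma~\ref{lower} and Theorem~\ref{lie}(a), $\xi\geq\ell_k(c)-o(1)$ for every choice of the relators. Markov's inequality now shows that $\xi\to\ell_k(c)$ in probability. As $\ell_k(c)>0$, the class is exactly $k$ with probability tending to $1$. The earlier factors of the lower central series contribute at most $kn^{k-1}$ to $\log_p|G|$, which gives the statement about the order.
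\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{extremal}}]
Let $\psi_k<c<\psi_{k-1}$. By Theorem~\ref{random}, for all large $n$ there is a finite $p$-group of class $k-1$ with minimal number of generators $n$ and at most $cn^2$ relations. Hence $\limsup r_{n,k}/n^2\leq\psi_k$.

Conversely, let $0<c<\psi_k$. Suppose that a pro-$p$ group $G$ has minimal number of generators $n$ and can be defined by at most $cn^2$ relations. Then it is the quotient of $F$ by $\lfloor cn^2\rfloor$ relations in $\Phi(F)$, some of which may be trivial. Since $\ell_k(c)>0$, Lemma~\ref{lower} and Theorem~\ref{lie}(a) show that $\gamma_k(G)\neq1$ once $n$ exceeds a bound independent of $G$. This gives the lower bound, for finite and infinite groups alike.
\end{proof}

\bigskip

Our theorems locate the thresholds for groups only up to $o(n^2)$ relations, and they do not settle the exact form of Anick's conjecture. We expect the transitions to be much narrower.

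\begin{conj}
If $r=\lfloor n^2/4\rfloor+1$, then $G_{n,r}$ is finite with probability tending to $1$.
\end{conj}

\begin{conj}
For every $k\geq2$ we have $r_{n,k}=\psi_kn^2+O(n)$.
\end{conj}

\end{document}
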